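\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Exd}{\mathbb{E}}
\newcommand{\probd}{\mathbb{P}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title{Gevrey regularity and Griffiths singularities\\ in the localized phase of the pinning model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free energy of the pinning model with i.i.d.\ site disorder in the localized phase, assuming only that the charges have a finite exponential moment. Giacomin and Zamparo proved that it is of class Gevrey-3. We prove that it is of class Gevrey-2, and that for every tail exponent $\alpha\ge1$ of the inter-arrival law there are models in which the exponent 2 cannot be lowered. For $\alpha<1$ it can be lowered to any number larger than $(3+\alpha)/2$. We also show that Griffiths singularities do occur. For every inter-arrival law and finitely valued charges, the free energy is nowhere analytic between its critical point and that of the homogeneous model with the lowest charge, provided that the probability of the highest charge avoids a set of zero logarithmic capacity. For Gaussian charges, in contrast, the free energy is analytic in the whole localized phase.
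\end{abstract}

\tableofcontents

\section{The pinning model and the regularity of its free energy}

\subsection{The pinning model}

Let $T_1,T_2,\ldots$ be i.i.d.\ random variables with law $p$ on $\N:=\{1,2,\ldots\}$ and expectation $\Ex$. Let $X_a$ be the indicator function that $a$ is a \textit{contact}, i.e., a point of the renewal set $\{0,T_1,T_1+T_2,\ldots\}$. Given real \textit{charges} $\omega=\{\omega_a\}_{a\in\N}$, the partition function is
\[
Z_{n,h}(\omega):=\Ex\Big[\ee^{\sum_{a=1}^n(h+\omega_a)X_a}X_n\Big]\,,\qquad Z_{0,h}:=1\,.
\]
It is an entire function of $h$. For real $h$ we denote by $\Ex_{n,h,\omega}$ the expectation under the associated Gibbs measure. We put $Z^-_{n,h}(\omega):=\ee^{-h-\omega_n}Z_{n,h}(\omega)$ and $(\vartheta\omega)_a:=\omega_{a+1}$. Two assumptions are in force throughout.

\begin{assumption}\label{ass:p}
$p(t)=\ell(t)/t^{\alpha+1}>0$ for all $t\in\N$, where $\alpha\ge0$ and $\ell$ is slowly varying, and $\sum_tp(t)=1$.
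\end{assumption}

\begin{assumption}
Under a law $\probd$, with expectation $\Exd$, the charges are i.i.d.\ and $\Exd[\ee^{\eta|\omega_1|}]<\infty$ for some $\eta>0$.
\end{assumption}

This is the setting of Giacomin and Zamparo \cite{GZ}. They center the charges and allow $\sum_tp(t)<1$, but both differences amount to a translation of $h$.

The \textit{free energy} $f(h):=\lim_n\frac1n\Exd[\log Z_{n,h}]$ is finite, convex, non-negative and non-decreasing \cite{G}. The \textit{localized phase} is the interval $(h_c,+\infty)$, where $h_c:=\inf\{h:f(h)>0\}$. The free energy $F$ of the \textit{pure model} $\omega\equiv0$ vanishes for $h\le0$, and for $h>0$ it is the positive solution of $\sum_tp(t)\ee^{h-F(h)t}=1$. Hence
\[
h_-:=-\operatorname{ess\,inf}\omega_1\in(-\infty,+\infty]
\]
is, when finite, the critical point of the model in which every charge takes the lowest value. Since $\log Z_{n,h}$ is convex in $\omega$, we have $f(h)\ge F(h+\Exd[\omega_1])$ and so $h_c\le-\Exd[\omega_1]\le h_-$. In particular, $h_c<h_-$ unless the charges are almost surely constant.

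The one estimate that we import from \cite{GZ} is contained in its Proposition 1.3: for every $h>h_c$ there exist $C_o,\gamma_o>0$ such that
\begin{equation}\label{eq:mu}
\Exd\big[1/Z^-_{n,h}\big]\le C_o\ee^{-\gamma_on}\qquad\text{for all }n\in\N\,.
\end{equation}

\subsection{The main results}

Theorem 1.1 of \cite{GZ} bounds the derivative of order $r$ of $f$ in the localized phase by $c^r(r!)^3$. Our first result lowers the exponent.

\begin{theorem}\label{th:gevrey}
Let $s=2$, or let $\alpha<1$ and $s>(3+\alpha)/2$. For every $h_o>h_c$ there exists $c>0$ such that
\[
\sup_{h\ge h_o}\big|\partial_h^rf(h)\big|\le c^r(r!)^s\qquad\text{for all }r\in\N\,.
\]
Moreover, for $\probd$-a.e.\ $\omega$ there exists $A_\omega<\infty$ such that $\sup_{h\ge h_o}|\partial_h^r\log Z_{n,h}(\omega)|\le A_\omega c^r(r!)^sn$ for all $r,n\in\N$.
\end{theorem}

The second result shows that the exponent 2 is optimal. A set is \textit{polar} if it is contained in a Borel set of zero logarithmic capacity. A property holds for \textit{quasi-every} value of a parameter if it holds outside a polar set. Polar sets have Hausdorff dimension zero, and a countable union of polar sets is polar \cite{R}.

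\begin{theorem}\label{th:optimal}
Suppose that $\sum_ttp(t)<\infty$ and that the charges are bounded below and not almost surely constant. For $\lambda\in(0,1]$ let $f^\lambda$ be the free energy of the model with inter-arrival law $p_\lambda:=(1-\lambda)\delta_1+\lambda p$. The following conclusions hold for quasi-every $\lambda$:
\begin{itemize}
\item[(i)] $f^\lambda$ is not analytic at $h_-$, which is a point of the localized phase;
\item[(ii)] if there exists $a>0$ such that $\probd[\omega_1+h_-\le\epsilon]\ge\epsilon^a$ for all small $\epsilon>0$, then
\[
\limsup_{r\uparrow\infty}\frac{\log|\partial_h^rf^\lambda(h_-)|}{\log r!}=2\,.
\]
\end{itemize}
\end{theorem}

The law $p_\lambda$ satisfies Assumption \ref{ass:p} with the same $\alpha$ as $p$, and a finite mean is possible for every $\alpha\ge1$. Part (ii) covers, for instance, symmetric $\pm1$ charges and uniformly distributed charges.

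For finitely valued charges we can find all the singular points, with no restriction on $p$.

\begin{theorem}\label{th:griffiths}
Let $\nu$ be a probability measure with finite support in $(-\infty,0)$, and let the charges have law $(1-q)\delta_0+q\nu$. For quasi-every $q\in(0,1)$, the set of real points at which $f$ is not analytic is exactly the non-degenerate interval $[h_c,h_-]$.
\end{theorem}

Up to a translation, every non-degenerate law with finite support has this form. The last result identifies two situations without singularities.

\begin{theorem}\label{th:analytic}
The following conclusions hold:
\begin{itemize}
\item[(i)] $f$ is real analytic on $(h_-,+\infty)$;
\item[(ii)] if $\omega_1$ has a density $\varphi$ that extends holomorphically to a strip $|\operatorname{Im}z|<\delta$, with
\[
\sup_{|y|<\delta}\int_{\mathbb R}(1+|x|)\,|\varphi(x+iy)|\,\dd x<\infty\,,
\]
then $f$ is real analytic on $(h_c,+\infty)$.
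\end{itemize}
\end{theorem}

Part (ii) applies to Gaussian charges. More generally, it applies once an independent Gaussian variable of variance $b>0$ is added to each charge, because then $|\varphi(x+iy)|\le\ee^{y^2/(2b)}\varphi(x)$.

\subsection{Further comments on the results and comparisons with earlier work}

\begin{enumerate}
\item Smoothness of $f$ in the localized phase is due to Giacomin and Toninelli \cite{GT}, under stronger assumptions on the charges. To our knowledge the Gevrey-3 bound of \cite{GZ} was the best available, even for Gaussian charges. It is used in \cite{GZ2} and extended in \cite{GLZ} to correlated Gaussian disorder, which we do not consider. The proof in \cite{GZ} estimates joint cumulants one by one. We use zero-free regions of the partition function instead.

\item Rare regions can destroy analyticity away from the critical point, as Griffiths \cite{Gr} discovered for dilute Ising models. Kafri and Mukamel \cite{KM} predicted this for pinning models, from a reduced model in which the higher of two charges is infinite. Giacomin and Greenblatt \cite{GG} proved it for that reduced model, for a specific law $p$ with $\alpha=1/2$. For the true model, both the existence of such singularities and the optimal Gevrey class are left open in \cite[Remark 1.1 and Section 1.3]{GZ}, where it is suggested that the optimal class depends on $p$ and on the law of the charges. Theorems \ref{th:gevrey}, \ref{th:optimal} and \ref{th:analytic} confirm both dependences.

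\item Two questions are not settled here. We do not prove that the exceptional sets in Theorems \ref{th:optimal} and \ref{th:griffiths} are empty, so these theorems do not decide the case of one prescribed value of $\lambda$ or $q$. We also do not determine the optimal Gevrey exponent when $p$ has infinite mean.

\item Several of our tools have precedents. Decay of correlations is obtained in \cite{GT,GZ} by making two independent polymers meet, and we replace independence by a dependent coupling. The complex shift of the density in Theorem \ref{th:analytic} is used for random Schr\"odinger operators in \cite{CFS}. Analyticity in the probability weights is a theorem of Peres \cite{Pe} for Lyapunov exponents. Lemma \ref{lem:separate} is a form of the Bernstein--Siciak theorem on separate analyticity \cite{Si}. Potential theory is used to pass from divergence at one value of a parameter to divergence at quasi-every value by P\'erez-Marco \cite{PM}, after Ilyashenko, in small divisor problems.
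\end{enumerate}

\subsection{Organization of the rest of the paper}

Section \ref{sec:basics} collects facts about the pure model and about holomorphic functions. Section \ref{sec:coupling} introduces a coupling, which yields an exponentially convergent series for $f$ and zero-free regions for $Z_{n,h}$. Theorems \ref{th:gevrey} and \ref{th:analytic} are proved in Section \ref{sec:regularity}, Theorem \ref{th:optimal} in Section \ref{sec:optimal}, and Theorem \ref{th:griffiths} in Section \ref{sec:griffiths}. The last two proofs follow a common plan. Regularity for a non-polar set of values of the parameter propagates to a complex neighborhood of $\lambda=0$ or $q=0$, and there a positivity property of the Taylor coefficients rules it out.

The letters $C,c,\gamma$ denote positive constants that may change from line to line.

\section{Some basic facts}\label{sec:basics}

\subsection{The inter-arrival law and the pure model}

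By Potter's bounds \cite[Theorem 1.5.6]{BGT} and the positivity of $p$, there exists $\xi\ge1$ such that
\begin{equation}\label{eq:xi}
p(t')\le\xi p(t)\qquad\text{whenever }t'\ge t/2\,.
\end{equation}
It follows that
\begin{equation}\label{eq:ratio}
\frac{p(t'+d)}{p(t')}\le\xi^2\,\frac{p(t+d)}{p(t)}\qquad\text{for }1\le t'\le t\text{ and }d\ge0\,.
\end{equation}
Indeed, if $d\le t$ then $p(t'+d)\le\xi p(t')$ and $p(t)\le\xi p(t+d)$. If $d>t$ then $p(t'+d)\le\xi p(t+d)$ and $p(t)\le\xi p(t')$.

Adding a contact at site 1 to a configuration without one multiplies its weight by at least $\ee^{h+\omega_1}p(1)/\xi$. Hence, for all $n\in\N$,
\begin{equation}\label{eq:X1}
\Ex_{n,h,\omega}[X_1]\ge\big(1+\xi\ee^{-h-\omega_1}/p(1)\big)^{-1}\,.
\end{equation}

\begin{lemma}\label{lem:pure}
Every $h_o>0$ is the center of a disc $D\subset\{\operatorname{Re}z>0\}$ to which $F$ and $\rho(h):=1/\sum_ttp(t)\ee^{h-F(h)t}$ extend as bounded holomorphic functions, in such a way that $v_z(t):=\ee^{-F(z)t}Z_{t,z}(0)$ satisfies
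\[
|v_z(t)-\rho(z)|\le C\ee^{-\gamma t}\qquad\text{for all }z\in D\text{ and }t\ge0\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pure}]
For small $\zeta$ we have $\sum_tZ_{t,z}(0)\zeta^t=1/(1-\ee^z\sum_tp(t)\zeta^t)$. When $z=h_o$, the only zero of the denominator in $|\zeta|\le\ee^{-F(h_o)}$ is the simple zero $\ee^{-F(h_o)}$, because $p>0$. By Rouch\'e's theorem there is $R\in(\ee^{-F(h_o)},1)$ such that, for $z$ close to $h_o$, the denominator is bounded away from 0 on $|\zeta|=R$ and has exactly one zero $\ee^{-F(z)}$ inside. This zero is holomorphic in $z$. The residue theorem gives $Z_{t,z}(0)=\rho(z)\ee^{F(z)t}+O(R^{-t})$, uniformly in such $z$.
\end{proof}

\subsection{Tools from complex analysis}

Let $\disc(x,R)$ be the open disc of center $x$ and radius $R$. We use the following classical results. See \cite[Chapter 4]{R} for (TC) and \cite[Chapter 8]{T} for (B).

\begin{itemize}
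\item[(BC)] \textit{Borel--Carath\'eodory inequality.} If $\phi$ is holomorphic on $\disc(x,R)$, $\phi(x)=0$ and $\operatorname{Re}\phi\le B$, then $|\phi|\le2B$ on $\disc(x,R/2)$.

\item[(TC)] \textit{Two-constants theorem.} Let $E$ and $E'$ be compact subsets of a bounded domain $U$, with $E$ non-polar. There exists $\theta\in(0,1)$ such that, if $\phi$ is holomorphic with $|\phi|\le B$ on $U$ and $|\phi|\le b\le B$ on $E$, then $|\phi|\le b^{1-\theta}B^\theta$ on $E'$. If $U=\disc(x,R)$ with $x$ real and $|\phi|\le b$ on the real diameter, then this bound holds on $\disc(x,\theta R/2)$ for every $\theta\in(0,1)$.

\item[(B)] \textit{Bernstein's theorems.} Let $J$ be a compact interval and $\gamma>0$. There is a complex neighborhood of $J$ on which every polynomial $Q$ satisfies $|Q|\le\ee^{\gamma\deg Q}\max_J|Q|$. A continuous function on $J$ extends holomorphically to a neighborhood of $J$ if and only if its Chebyshev coefficients decay exponentially. We then call it \textit{analytic on $J$}.
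\end{itemize}

\begin{lemma}\label{lem:separate}
Let $J$ be a compact interval and $U$ a bounded domain containing $0$. Let $\phi$ be bounded and continuous on $J\times U$ and holomorphic in the second variable. If $\phi(\cdot,\zeta)$ is analytic on $J$ for a non-polar set of $\zeta$, then $\phi$ extends holomorphically to a neighborhood of $J\times\{0\}$ in $\mathbb C^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:separate}]
The Chebyshev coefficients $c_k(\zeta)$ of $\phi(\cdot,\zeta)$ are holomorphic and uniformly bounded on $U$. For some $j\in\N$ the set $\{\zeta:|c_k(\zeta)|\le j\ee^{-k/j}\text{ for all }k\}$ is non-polar. Being closed in $U$, it contains a non-polar compact set. By (TC), $|c_k|\le C\ee^{-\gamma k}$ on a disc around $0$. By (B), the Chebyshev series then converges uniformly on a neighborhood of $J\times\{0\}$.
\end{proof}

\section{Coupling estimates}\label{sec:coupling}

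\subsection{A coupling of descending chains}

A \textit{descending chain} is a Markov chain on $\{0,\ldots,n\}$, stopped at $0$, whose transition probability $P(x,y)$ is positive exactly when $y<x$. Its \textit{hazard} is $H(x,y):=P(x,y)/\sum_{y'\le y}P(x,y')$. We consider chains for which there is $K\ge1$ with
\begin{equation}\label{eq:hazard}
H(x,y)\le KH(x',y)\qquad\text{for all }y<x'<x\,.
\end{equation}
The main example is the \textit{polymer chain}, defined for real $h$ by
\begin{equation}\label{eq:chain}
P(x,y):=\frac{p(x-y)\psi(y)}{\psi^-(x)}\,,\qquad\psi(y):=Z_{y,h}(\omega)\,,\qquad\psi^-(x):=Z^-_{x,h}(\omega)\,.
\end{equation}
When it starts from $x$, its range is distributed as the set of contacts in $[0,x]$ under $\Ex_{x,h,\omega}$. Since
\begin{equation}\label{eq:invH}
\frac1{H(x,y)}=\sum_{y'\le y}\frac{p(x-y')}{p(x-y)}\,\frac{\psi(y')}{\psi(y)}\,,
\end{equation}
inequality \eqref{eq:ratio} gives \eqref{eq:hazard} with $K=\xi^2$, whatever $h$ and $\omega$ are.

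We couple the chains with different starting points by a \textit{sweep}. Take independent uniform variables $U_y$ on $[0,1]$, with law $\mathbf P$ and expectation $\mathbf E$, and examine the sites $y=n-1,\ldots,0$ in this order. A chain whose current position is $x>y$ moves to $y$ if $U_y\le H(x,y)$, and otherwise it stays at $x$. Each chain has transition probabilities $P$. Two chains coincide from their \textit{meeting point} $Y$ on, where $Y$ is the largest common point of their ranges.

Suppose that the sweep has passed both starting points and that the chains have not met. Call \textit{upper chain} the one with the larger current position. It remains the upper chain until it moves. By \eqref{eq:hazard} we have the following property.
\begin{itemize}
\item[(M)] Given the past, and given that the upper chain moves to the site under examination, the two chains meet there with probability at least $1/K$.
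\end{itemize}

\subsection{A series for the free energy}

For $n\in\N$ put
\begin{equation}\label{eq:G}
G_n(h,\omega):=\log\frac{Z_{n+1,h}(\omega)\,Z_{n-1,h}(\vartheta\omega)}{Z_{n,h}(\omega)\,Z_{n,h}(\vartheta\omega)}=\log\frac{\Ex_{n,h,\omega}[X_1]}{\Ex_{n+1,h,\omega}[X_1]}\,,\qquad g_n(h):=\Exd[G_n(h,\cdot)]\,.
\end{equation}
The function $G_n$ depends only on $h+\omega_1,\ldots,h+\omega_n$. Telescoping twice gives
\begin{equation}\label{eq:telescope}
\log Z_{n,h}(\omega)=\sum_{a=1}^n\big(h+\omega_a+\log p(1)\big)+\sum_{i=0}^{n-2}\sum_{m=1}^{n-1-i}G_m(h,\vartheta^i\omega)\,.
\end{equation}

\begin{lemma}\label{lem:decay}
Let $h_1>h_c$ and $\epsilon_n(\omega):=\sup\{|G_n(h_1,\omega')|:\omega'_a\ge\omega_a\text{ for all }a\}$. Then $\Exd[\epsilon_n]\le C\ee^{-\gamma n}$ for all $n\in\N$.
\end{lemma}

In particular $|G_n(h,\omega)|\le\epsilon_n(\omega)$ for $h\ge h_1$, so \eqref{eq:telescope} yields
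\begin{equation}\label{eq:series}
f(h)=h+\Exd[\omega_1]+\log p(1)+\sum_{n\in\N}g_n(h)\qquad\text{for }h>h_c\,.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Fix $\omega'\ge\omega$ and couple the polymer chains for $(h_1,\omega')$ that start from $n+1$ and from $n$. If $Y\ge1$, then either both visit site 1 or neither does. So
\[
\big|\Ex_{n,h_1,\omega'}[X_1]-\Ex_{n+1,h_1,\omega'}[X_1]\big|\le\mathbf P[Y=0]\,.
\]
Let $\Delta_n(\omega)$ be the supremum of the left-hand side over $\omega'\ge\omega$.

If $Y<n$, split the sweep from $n-1$ down to $Y$ into rounds, each of which ends when the current upper chain moves. By (M), there are more than $j$ rounds with probability at most $(1-1/K)^j$. The jump that ends a round covers all the sites examined in that round. Hence, if $Y=0$ and there are at most $j$ rounds, then one of the two chains has a family of at most $j$ jumps of total length at least $n/2$.

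By the Markov property, a chain makes prescribed jumps $b_k\to a_k$, $1\le k\le i$, with probability at most $\prod_kP(b_k,a_k)$. Since $\psi^-(b)\ge\psi(a)Z^-_{b-a,h_1}(\vartheta^a\omega')$, we have
\[
P(b,a)\le1/Z^-_{b-a,h_1}(\vartheta^a\omega)\,.
\]
The right-hand side depends only on $\omega_{a+1},\ldots,\omega_{b-1}$, so these bounds are independent for distinct jumps of one chain. A union bound over the endpoints and \eqref{eq:mu} give
\[
\Exd[\Delta_n]\le(1-1/K)^j+2\ee^{-\gamma_on/2}\sum_{i=1}^j\binom{n+1}{i}^{2}C_o^i\,.
\]
Taking $j=\lfloor\delta n\rfloor$ with $\delta$ small, we get $\Exd[\Delta_n]\le C\ee^{-\gamma n}$.

Put $m:=1+\xi\ee^{-h_1-\omega_1}/p(1)$ and $\theta:=\min\{1,\eta\}/2$. By \eqref{eq:X1} and \eqref{eq:G}, $\epsilon_n\le\log(1+m\Delta_n)\le(m\Delta_n)^\theta/\theta$. The Cauchy--Schwarz and Jensen inequalities give $\theta\,\Exd[\epsilon_n]\le\Exd[m^{2\theta}]^{1/2}\,\Exd[\Delta_n]^\theta$, and $\Exd[m^{2\theta}]$ is finite.
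\end{proof}

\subsection{Zero-free regions}

Given a descending chain and complex numbers $w(x,y)$, define $\chi$ by
\begin{equation}\label{eq:chi}
\chi(0):=1\,,\qquad\chi(x):=\sum_{y<x}P(x,y)\ee^{w(x,y)}\chi(y)\,.
\end{equation}
For the polymer chain and $w\equiv z-h$ we have $\chi(x)=Z_{x,z}(\omega)/Z_{x,h}(\omega)$.

\begin{lemma}\label{lem:nonzero}
For every $K\ge1$ there exists $\varepsilon_K>0$ with the following property. Consider a descending chain satisfying \eqref{eq:hazard}, a number $\tau\ge1$, and a partition of $\{0,\ldots,n\}$ into consecutive blocks $I_0=\{0\},I_1,I_2,\ldots$ such that:
\begin{itemize}
\item[(a)] $P(x,I_j)\ge P(x,I_0\cup\cdots\cup I_j)/K$ whenever $x>\max I_j$;
\item[(b)] from any starting point, the expected number of visits to any block is at most $\tau$.
\end{itemize}
If $|w|\le\varepsilon_K/\tau$, then $|\chi(x)|\ge\ee^{-x}$ for all $x$.
\end{lemma}

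\begin{proof}[Proof of Lemma \ref{lem:nonzero}]
Let $d(x)$ be the index of the block of $x$. Call $x'<x$ \textit{neighbors} if $d(x)-d(x')\le1$. Couple the chains started from two neighbors. Let $L:=d(x)-d(Y)$, and let $N$ be the total number of jumps that the two chains make to reach $Y$. We show below that there are $\gamma\in(0,1)$ and $C_K$, depending only on $K$, such that
\begin{equation}\label{eq:expmoment}
\mathbf E\big[\ee^{\gamma(L+N/\tau)}\big]\le C_K\,.
\end{equation}
Assuming this, we prove by induction on $x$ that
\begin{equation}\label{eq:harnack}
|\chi(x)-\chi(x')|\le(1-\ee^{-\gamma})|\chi(x')|\qquad\text{for all neighbors }x'<x\,.
\end{equation}
This implies $|\chi(x)|\ge\ee^{-\gamma}|\chi(x')|$, and hence the lemma.

Let $W$ and $W'$ be the sums of $w$ along the two paths down to $Y$. The event $\{Y=y\}$ and, on it, the sums $W$ and $W'$ are determined by the variables $U_{y'}$ with $y'\ge y$. Therefore
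\[
\chi(x)-\chi(x')=\mathbf E\big[(\ee^W-\ee^{W'})\chi(Y)\big]\,.
\]
One passes from $Y$ to $x'$ through at most $L+1$ pairs of neighbors, so the inductive hypothesis gives $|\chi(Y)|\le\ee^{\gamma(L+1)}|\chi(x')|$. If $|w|\le\varepsilon\gamma/\tau$ with $\varepsilon\le1$, then
\[
|\ee^W-\ee^{W'}|\le\ee^{|W|+|W'|}-1\le\ee^{\varepsilon\gamma N/\tau}-1\le\varepsilon\ee^{\gamma N/\tau}\,.
\]
Thus $|\chi(x)-\chi(x')|\le\varepsilon\ee^\gamma C_K|\chi(x')|$, which is \eqref{eq:harnack} for $\varepsilon$ small.

\smallskip
\noindent\textit{The bound \eqref{eq:expmoment}.} Suppose that the chains have not met when the sweep enters a block of index smaller than $d(x')$. By (a) and (M), they meet in this block with conditional probability at least $K^{-2}$. Hence $\mathbf P[L>m+1]\le(1-K^{-2})^m$.

By (b), Markov's inequality and the Markov property, the number $V$ of visits of one chain to one block satisfies $\mathbf P[V\ge k\lceil2\tau\rceil]\le2^{-k}$, from any starting point. So $\mathbf E[\ee^{V/(6\tau)}]\le C_1$ with an absolute constant $C_1$. By the Markov property again, the number $V_m$ of visits to $m$ given blocks satisfies $\mathbf E[\ee^{V_m/(6\tau)}]\le C_1^m$. Hence $\mathbf P[V_m>C_2\tau m]\le\ee^{-m}$ with $C_2:=6(1+\log C_1)$. On $\{L<m\}$, all the jumps counted by $N$ start in the $m$ blocks of indices $d(x)-m+1,\ldots,d(x)$. Therefore
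\[
\mathbf P\big[L+N/\tau>(1+2C_2)m\big]\le\mathbf P[L\ge m]+2\ee^{-m}\,,
\]
which proves \eqref{eq:expmoment}.
\end{proof}

The following choice of blocks will be used twice. Suppose that $P(x,y)$ is proportional, as a function of $y$, to $k(x-y)\psi(y)$, where $\psi>0$ and $0<k_*\le k\le1$. Put $\Psi(x):=\sum_{y\le x}\psi(y)$ and $b_0:=0$. Let $b_j$ be the first $x$ with $\Psi(x)\ge2\Psi(b_{j-1})/k_*$, or $b_j:=n$ if there is none. We call $I_j:=(b_{j-1},b_j]$ the \textit{growth blocks}. If $x>b_j$, then
\[
\sum_{y\in I_j}k(x-y)\psi(y)\ge(2-k_*)\Psi(b_{j-1})\ge\sum_{y\le b_{j-1}}k(x-y)\psi(y)\,,
\]
so (a) holds with $K=2$. Moreover,
\begin{equation}\label{eq:blocks}
\Psi(b_{j-1})\le\Psi(x-1)<2\Psi(b_{j-1})/k_*\qquad\text{for }x\in I_j\,.
\end{equation}

\begin{proposition}\label{prop:strips}
Let $p_n:=\min_{t\le n}p(t)$. For every real sequence $\omega$ and $n\in\N$, we have $Z_{n,z}(\omega)\ne0$ in each of the following cases:
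\begin{itemize}
\item[(i)] $|\operatorname{Im}z|<\pi/n$;
\item[(ii)] $|\operatorname{Im}z|\le c\sqrt{p_n}/(1+\log(1/p_n))$, where $c>0$ depends only on $p$;
\item[(iii)] $\operatorname{Re}z+\omega_a\ge\delta>0$ for all $a$ and $|\operatorname{Im}z|\le c_\delta$, where $c_\delta>0$ depends only on $p$ and $\delta$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:strips}]
The partition function is a combination of $\ee^z,\ldots,\ee^{nz}$ with positive coefficients. Its imaginary part is therefore non-zero for $0<|\operatorname{Im}z|<\pi/n$, which gives (i). For the other two parts we apply Lemma \ref{lem:nonzero} to the polymer chain \eqref{eq:chain} with $h:=\operatorname{Re}z$.

\smallskip
\noindent\textit{Part (ii).} Take the growth blocks with $k=p$ and $k_*=p_n$. Since $p_n\Psi(x-1)\le\psi^-(x)\le\Psi(x-1)$, bound \eqref{eq:blocks} shows that the values of $\psi^-$ on a block are covered by at most $2+2\log_2(1/p_n)$ intervals of the form $[\Lambda,2\Lambda)$. So it suffices to show that the expected number of visits to $A:=\{x\ge1:\Lambda\le\psi^-(x)<2\Lambda\}$ is at most $6/\sqrt{p_n}$.

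Let $B:=\{y:\psi(y)\ge\Lambda/2\}$, and let $\#(x)$ be the number of points of $B$ smaller than $x$. This number does not increase along the path. From $x\in A$ the chain jumps outside $B$ with probability at most $\frac12\sum_tp(t)=\frac12$. It jumps to any given point $y<x$ of $B$ with probability at least $p_n/4$.

Put $m:=\lceil1/\sqrt{p_n}\rceil$. At a visit to $A$ with $\#\ge m$, the chain jumps to one of the $m$ smallest points of $B$ with probability at least $mp_n/4$, and afterwards $\#<m$. The expected number of such visits is thus at most $4/\sqrt{p_n}$. At every visit to $A$ we have $\#\ge1$, and $\#$ decreases with probability at least $1/2$. The expected number of visits with $\#<m$ is thus at most $2(m-1)\le2/\sqrt{p_n}$.

\smallskip
\noindent\textit{Part (iii).} By Lemma \ref{lem:pure}, $\psi(y)\ge\psi(y')Z_{y-y',\delta}(0)\ge c\,\ee^{F(\delta)(y-y')}\psi(y')$ for $y'\le y$. By \eqref{eq:invH} and \eqref{eq:xi}, the hazard is then bounded below by a constant that depends only on $p$ and $\delta$. So Lemma \ref{lem:nonzero} applies with blocks consisting of single sites and $\tau=1$.
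\end{proof}

\section{Regularity estimates}\label{sec:regularity}

\begin{proof}[Proof of Theorem \ref{th:gevrey}]
Pick $h_1\in(h_c,h_o)$ and let $\epsilon_n$ be as in Lemma \ref{lem:decay}. Note that $p_n=n^{-1-\alpha+o(1)}$. By part (i) of Proposition \ref{prop:strips} if $s=2$, and by part (ii) otherwise, there exists $0<c_o\le\min\{1,h_o-h_1\}$ such that
\begin{equation}\label{eq:zerofree}
Z_{m,z}(\omega)\ne0\qquad\text{for }m\le n+1\,,\ h\ge h_o\,,\ |z-h|<\delta_n:=c_on^{1-s}\,.
\end{equation}
On $\disc(h,\delta_n)$ we have $|Z_{m,z}/Z_{m,h}|\le\ee^m$, so (BC) gives $|\log(Z_{m,z}/Z_{m,h})|\le2m$ on $\disc(h,\delta_n/2)$. By \eqref{eq:G}, $G_n(\cdot,\omega)$ is holomorphic on the latter disc and bounded there by $\epsilon_n+8n$. On the real diameter it is bounded by $\epsilon_n$. By (TC) with $\theta=1/2$, it is bounded by $\epsilon_n':=\epsilon_n+\sqrt{8n\epsilon_n}$ on $\disc(h,\delta_n/8)$. Cauchy's estimates and Lemma \ref{lem:decay} give
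\begin{equation}\label{eq:Gder}
\sup_{h\ge h_o}|\partial_h^rG_n(h,\omega)|\le r!\,\big(8n^{s-1}/c_o\big)^r\epsilon'_n(\omega)\,,\qquad\Exd[\epsilon_n']\le C\ee^{-2\gamma n}\,.
\end{equation}
The inequality $x^r\le r!\,\ee^x$ implies $n^{(s-1)r}\le C^r(r!)^{s-1}\ee^{\gamma n}$. Hence
\[
\sum_{n\in\N}\,\sup_{h\ge h_o}|\partial_h^rG_n(h,\omega)|\le C^r(r!)^s\Lambda(\omega)\,,\qquad\Lambda:=\sum_{n\in\N}\ee^{\gamma n}\epsilon_n'\,,
\]
and $\Exd[\Lambda]<\infty$. We can therefore differentiate \eqref{eq:series} term by term, which gives the bound on $\partial_h^rf$. The bound on $\partial_h^r\log Z_{n,h}(\omega)$ follows from \eqref{eq:telescope}, since $\sup_n\frac1n\sum_{i<n}\Lambda(\vartheta^i\omega)$ is almost surely finite by Birkhoff's ergodic theorem. This last step is the one used in \cite{GZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:analytic}]
If $h_o>h_1>h_-$, then part (iii) of Proposition \ref{prop:strips} gives \eqref{eq:zerofree} almost surely with $s=1$. The previous proof then yields $\sup_{h\ge h_o}|\partial_h^rf(h)|\le c^rr!$, which proves (i).

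For (ii), fix $h>h_c$ and $0<R<\min\{\delta,h-h_c\}$. By \eqref{eq:X1}, $|G_n(0,x)|\le C(1+|x_1|)$ for $x\in\mathbb R^n$. The formula
\[
g_n(z)=\int_{\mathbb R^n}G_n(0,x)\prod_{a=1}^n\varphi(x_a-z)\,\dd x
\]
holds for real $z$ and extends $g_n$ to $\disc(h,R)$, with $|g_n|\le C^n$. The extension is holomorphic, because the mean value inequality for $\varphi$ provides a locally uniform integrable bound on the integrand. On the real diameter $|g_n|\le C\ee^{-\gamma n}$ by Lemma \ref{lem:decay}. By (TC) with $\theta$ small, $|g_n|\le C\ee^{-\gamma n/2}$ on $\disc(h,\theta R/2)$. So the series \eqref{eq:series} converges uniformly on this disc.
\end{proof}

\section{The singularity at $h_-$ and the optimality of the exponent 2}\label{sec:optimal}

In this section the hypotheses of Theorem \ref{th:optimal} are in force. We translate the charges so that $\operatorname{ess\,inf}\omega_1=0$, i.e., $h_-=0$. We write $Z^\lambda_{n,h}$ for the partition function built on $p_\lambda$. It is a polynomial in $\lambda$, so $\lambda$ may be complex.

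\subsection{Complex values of $\lambda$}

\begin{lemma}\label{lem:lambda}
There exists a bounded domain $U\supset[0,1]$ such that, for every $r\in\N$, the functions $\frac1n\Exd[\partial_h^r\log Z^\lambda_{n,h}]$ are continuous in $(h,\lambda)\in[0,1]\times U$, holomorphic in $\lambda$, and converge uniformly as $n\uparrow\infty$. The limit $B_r(h,\lambda)$ satisfies $|B_r|\le C^r(r!)^2$ and equals $\partial_h^rf^\lambda(h)$ for $\lambda\in(0,1]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:lambda}]
Let $U_\delta$ be the complex $\delta$-neighborhood of $[0,1]$. We show below that there exist $\delta,C>0$ such that, for every $n\in\N$ and every non-negative sequence $\omega$,
\begin{equation}\label{eq:twosided}
C^{-n}\le\ee^{-\sum_{a=1}^n\omega_a}\,|Z^\lambda_{n,z}(\omega)|\le C^n\qquad\text{if }\lambda\in U_\delta\text{ and }|z|<\delta/n\,.
\end{equation}
We apply this to the charges $h+\omega_a$ with $h\in[0,1]$. By (BC) and Cauchy's estimates, $|\partial_h^r\log Z^\lambda_{n,h}|\le r!(Cn)^{r+1}$ on $[0,1]\times U_\delta$. So $A_{n,r}:=\Exd[\partial_h^r\log Z^\lambda_{n,h}]$ is continuous there and holomorphic in $\lambda$, and
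\[
b_{n,r}:=A_{n+1,r}-2A_{n,r}+A_{n-1,r}\qquad\text{satisfies}\qquad|b_{n,r}|\le r!(Cn)^{r+1}\,.
\]
For real $\lambda\in(0,1]$ we have $b_{n,r}=\partial_h^rg_n$ and $h_c<0$. By \eqref{eq:Gder} with $s=2$, the compact sets
\[
\big\{\lambda\in[\tfrac12,1]:\ |b_{n,r}(h,\lambda)|\le r!(jn)^{r+1}\ee^{-n/j}\text{ for all }n,r\in\N\text{ and }h\in[0,1]\big\}\,,\qquad j\in\N\,,
\]
cover $[\frac12,1]$. One of them is non-polar, so (TC) gives $|b_{n,r}|\le r!(Cn)^{r+1}\ee^{-\gamma n}$ on $[0,1]\times U_{\delta/2}$. Since $A_{n,r}/n=\mathbf 1_{\{r=1\}}+\sum_{m<n}(1-m/n)b_{m,r}$, the lemma follows with $U:=U_{\delta/2}$, the limit being identified by \eqref{eq:series}.

\smallskip
\noindent\textit{The bound \eqref{eq:twosided}.} The upper bound follows by summing the moduli of the weights of the $2^{n-1}$ configurations. For the lower bound put $u_{\lambda,z}(t):=Z^\lambda_{t,z}(0)$ and $\bar p(t):=\sum_{t'>t}p(t')$. We have
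\[
(1-\zeta)\sum_{t\ge0}u_{\lambda,0}(t)\zeta^t=\Big(1-\lambda+\lambda\sum_{t\ge0}\bar p(t)\zeta^t\Big)^{-1}\,.
\]
The series in parentheses has summable coefficients because $p$ has finite mean. For $\lambda\in[0,1]$ it has no zero in the closed unit disc, because it is positive at $\zeta=1$ and $p_\lambda(1)>0$. By Wiener's lemma it is invertible in the Banach algebra of power series with summable coefficients. As inversion is continuous, the map $\lambda\mapsto u_{\lambda,0}$ is continuous for the supremum norm on a complex neighborhood of $[0,1]$. By the renewal theorem and compactness, there exists $k_*>0$ such that $k_*\le u_{\lambda',0}\le1$ for all $\lambda'\in[0,1]$.

Expanding $\ee^{zX_a}=1+(\ee^z-1)X_a$ for $0<a<t$ shows that, if $|u_{\lambda,0}|\le2$ and $1\le t\le n$, then
\[
|\ee^{-z}u_{\lambda,z}(t)-u_{\lambda,0}(t)|\le2\big[(1+2|\ee^z-1|)^n-1\big]\,.
\]
Consequently, if $\lambda'\in[0,1]$, $|\lambda-\lambda'|<\delta$ and $|z|<\delta/n$, then
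\begin{equation}\label{eq:wsmall}
u_{\lambda,z}(t)=\ee^{w(t)}u_{\lambda',0}(t)\qquad\text{for }1\le t\le n\,,
\end{equation}
where $\max_t|w(t)|$ tends to 0 with $\delta$, uniformly in $n$, $z$, $\lambda$ and $\lambda'$.

By continuity we may suppose that all the charges are positive. Put $\beta_0:=1$ and $\beta_a:=\ee^{\omega_a}-1$ for $a\ge1$. Put also $\phi(0):=1$ and $\phi(x):=\ee^{-\omega_x}Z^\lambda_{x,z}(\omega)$. Expanding $\ee^{\omega_aX_a}=1+\beta_aX_a$ gives
\[
\phi(x)=\sum_{y<x}u_{\lambda,z}(x-y)\beta_y\phi(y)\,.
\]
Let $\phi_o$ be the function $\phi$ for the parameters $(\lambda',0)$, let $\psi(y):=\beta_y\phi_o(y)$, and consider the descending chain $P(x,y):=u_{\lambda',0}(x-y)\psi(y)/\phi_o(x)$. By \eqref{eq:wsmall}, $\chi:=\phi/\phi_o$ solves \eqref{eq:chi} with $w(x,y)=w(x-y)$.

The hazard $H(x,y)$ is within a factor $1/k_*$ of $\psi(y)/\Psi(y)$, so \eqref{eq:hazard} holds with $K=k_*^{-2}$. By \eqref{eq:blocks}, at each step the chain leaves its current growth block with probability at least $k_*^2/2$. Hence Lemma \ref{lem:nonzero} applies with $K=\tau=2/k_*^2$. For $\delta$ small it gives
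\[
|Z^\lambda_{n,z}(\omega)|\ge\ee^{-n}Z^{\lambda'}_{n,0}(\omega)\ge\ee^{-n}p(1)^n\ee^{\sum_{a=1}^n\omega_a}\,.\qedhere
\]
\end{proof}

\subsection{The expansion at $\lambda=0$}

We use the alternating sign property of the Mayer series \cite[Section 2]{SS}. Consider a finite graph with a variable $x_I$ at each vertex $I$, and let $\Xi(x)$ be the sum, over the independent sets of vertices, of the product of their variables. Then all the Taylor coefficients of $-\log\Xi(-x)$ at $x=0$ are non-negative.

\begin{lemma}\label{lem:mayer}
Suppose that $s\ge1$ and that $|B_r(0,\lambda)|\le C^r(r!)^s$ for all $r\in\N$ and all $\lambda$ in a disc around $0$. Then there exists $C_1$ such that, for all $r,l,t\in\N$,
\begin{equation}\label{eq:mayer}
\frac{(lt)^r}{l\,r!}\;p(t+1)^l\;\Exd\big[\ee^{-l\omega_1}\big]^t\le C_1^{r+l}\big((r+l)!\big)^{s-1}\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:mayer}]
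Introduce the variables $y:=h+\log p_\lambda(1)$ and $\mu:=\lambda/p_\lambda(1)$. With $b:=1-p(1)$, the inverse change of variables is
\begin{equation}\label{eq:change}
h=y+\log(1+b\mu)\,,\qquad\lambda=\frac{\mu}{1+b\mu}\,.
\end{equation}
It fixes the origin and is holomorphic and bounded for $|y|,|\mu|\le1/2$.

A configuration is determined by its maximal intervals $I\subseteq\{1,\ldots,n-1\}$ without contacts, which are pairwise disjoint and non-adjacent. Factoring out the weight of the configuration in which every site is a contact, we get
\[
Z^\lambda_{n,h}(\omega)=p_\lambda(1)^n\,\ee^{nh+\sum_{a=1}^n\omega_a}\;\Xi_n\,,\qquad x_I=\mu\,p(|I|+1)\,\ee^{-|I|y-\sum_{a\in I}\omega_a}\,.
\]
Here $\Xi_n$ is the polynomial $\Xi$ of the graph in which two intervals are joined if they intersect or are adjacent. Since $\omega\ge0$, the series of $\log\Xi_n$ converges near $(y,\mu)=(0,0)$ uniformly in $\omega$.

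Let $m_n$ be the coefficient of $y^r\mu^l$ in $\frac1n\Exd[\log\Xi_n]$. By the alternating sign property, all the monomials of degree $l$ in the variables $x_I$ contribute to $m_n$ with the same sign $(-1)^{l-1+r}$. The monomial $x_I^l$ has coefficient $(-1)^{l-1}/l$, and there are $n-t$ intervals with $|I|=t$. So $\liminf_n|m_n|$ is at least the left-hand side of \eqref{eq:mayer}.

On the other hand, $m_n$ is obtained by substituting \eqref{eq:change} in the Taylor expansion of $\frac1n\Exd[\log\Xi_n]$ in $(h,\lambda)$. Only the terms $h^i\lambda^j$ with $i\ge1$ and $i+j\le r+l$ contribute. By Lemma \ref{lem:lambda} their coefficients converge as $n\uparrow\infty$. By the hypothesis and Cauchy's estimates, the limits are bounded by $C^{i+j}(i!)^{s-1}$. The limiting polynomial is therefore bounded by $C^{r+l}((r+l)!)^{s-1}$ for $|y|,|\mu|\le1/2$. Cauchy's estimates in $(y,\mu)$ now bound $\lim_n|m_n|$ by the right-hand side of \eqref{eq:mayer}.
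\end{proof}

\begin{proof}[Proof of Theorem \ref{th:optimal}]
\textit{Part (i).} Suppose that $f^\lambda$ is analytic at 0 for a non-polar set of $\lambda$. Then, for some $j\in\N$, it is analytic on $[0,1/j]$ for a non-polar set of $\lambda$. By Lemma \ref{lem:separate}, $B_1$ extends holomorphically to a neighborhood of $(0,0)$. The derivative of order $r-1$ of the extension at $h=0$ equals $B_r(0,\lambda)$ for small $\lambda>0$, and hence for small complex $\lambda$. So Lemma \ref{lem:mayer} applies with $s=1$.

Take an integer $A>C_1$, and put $l=Am$ and $r=mt$ with $m\in\N$. Then $(lt)^r/r!\ge A^{mt}$. Taking $t$-th roots in \eqref{eq:mayer} and letting $t\uparrow\infty$ gives $A^m\,\Exd[\ee^{-Am\omega_1}]\le C_1^m$. Since $\operatorname{ess\,inf}\omega_1=0$, taking $m$-th roots and letting $m\uparrow\infty$ gives $A\le C_1$, a contradiction.

\smallskip
\noindent\textit{Part (ii).} The superior limit is at most 2 by Theorem \ref{th:gevrey}. Suppose that it is smaller than 2 for a non-polar set of $\lambda$. Then one of the compact sets
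\[
\big\{\lambda\in[0,1]:\ |B_r(0,\lambda)|\le j(r!)^{2-1/j}\text{ for all }r\in\N\big\}\,,\qquad j\in\N\,,
\]
is non-polar. By (TC) and Lemma \ref{lem:lambda}, the hypothesis of Lemma \ref{lem:mayer} holds with some $s\in[1,2)$.

For large $l$ we have $\Exd[\ee^{-l\omega_1}]\ge\ee^{-1}l^{-a}$. Take $l=t=\lfloor r/\log r\rfloor$ and let $r\uparrow\infty$. Then $p(t+1)^l\,\Exd[\ee^{-l\omega_1}]^t\ge\ee^{-Cr}$, so the logarithm of the left-hand side of \eqref{eq:mayer} is $(1+o(1))\,r\log r$. That of the right-hand side is $(s-1+o(1))\,r\log r$. This contradicts $s<2$.
\end{proof}

\section{The Griffiths phase}\label{sec:griffiths}

In this section the charges have law $(1-q)\delta_0+q\nu$, and we write $\Exd_q$, $f_q$ and $h_c(q)$. The smallest point of the support of $\nu$ is $-M$, so $h_-=M$. As the charges are non-positive, $h_c(q)\ge0$.

A \textit{pattern} is a finitely supported sequence $\sigma=\{\sigma_a\}_{a\in\mathbb Z}$ whose non-zero entries lie in the support of $\nu$. We denote by $|\sigma|$ and $\diam\sigma$ the cardinality and the diameter of its support, and we put $\nu(\sigma):=\prod_{a:\sigma_a\ne0}\nu(\{\sigma_a\})>0$. We write $\tau\preceq\sigma$ if $\tau$ is obtained from $\sigma$ by setting some entries, possibly none, to 0.

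Given $h_o>0$, define on the disc $D$ of Lemma \ref{lem:pure} the holomorphic function
\begin{equation}\label{eq:R}
R_\sigma(z):=1+\rho(z)\sum_{l\ge1}\ \sum_{a_1<\cdots<a_l}\ \prod_{i=1}^l(\ee^{\sigma_{a_i}}-1)\prod_{i=1}^{l-1}v_z(a_{i+1}-a_i)\,.
\end{equation}
For real $h$, $R_\sigma(h)$ is the expectation of $\ee^{\sum_a\sigma_aX_a}$ for the stationary renewal process on $\mathbb Z$ with inter-arrival law $p(t)\ee^{h-F(h)t}$. In particular, $\ee^{-M|\sigma|}\le R_\sigma(h)\le1$. Theorem \ref{th:griffiths} follows from two lemmas on the zeros of these functions.

\begin{lemma}\label{lem:zeros}
If $h_o\in(0,M)$, then every disc centered at $h_o$ contains a zero of some $R_\sigma$.
\end{lemma}

\begin{lemma}\label{lem:nozeros}
Let $q_o\in(0,1)$ and let $J\subset(h_c(q_o),+\infty)$ be a non-degenerate compact interval with midpoint $h_o$. If $f_q$ is analytic on $J$ for a non-polar set of $q\in(0,q_o]$, then there is a disc centered at $h_o$ on which no $R_\sigma$ vanishes.
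\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:griffiths}]
The function $f_q$ vanishes below $h_c(q)$, and it is analytic above $M$ by Theorem \ref{th:analytic}. Suppose that it is analytic at some point of $[h_c(q),M]$. Since $h_c(q)<M$, it is then analytic on a non-degenerate compact interval $J\subset(h_c(q),M)$ with rational endpoints. Coupling the charges gives $|f_q-f_{q'}|\le M|q-q'|$, so there is a rational $q_o\in(q,1)$ with $J\subset(h_c(q_o),M)$. By the two lemmas, $q$ belongs to a polar set determined by $(q_o,J)$. There are only countably many such pairs.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zeros}]
It suffices to use patterns with entries $0$ and $-M$, so in this proof we take $\nu=\delta_{-M}$.

We first find $q$ with $h_c(q)=h_o$. Raising $\omega_a$ from $-M$ to $0$ increases $\log Z_{n,h}$ by at most $(\ee^M-1)\Ex_{n,h,\omega}[X_a]$. Here the expectation may be computed with either value of $\omega_a$, since it increases with $\omega_a$. Hence
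\[
0\le-\partial_q\Exd_q[\log Z_{n,h}]\le(\ee^M-1)\,\partial_h\Exd_q[\log Z_{n,h}]\,.
\]
This gives $f_{q+\delta}(h)\le f_q(h)\le f_{q+\delta}(h+(\ee^M-1)\delta)$ for $\delta>0$, so $h_c(\cdot)$ is continuous on $[0,1]$. As $h_c(0)=0$ and $h_c(1)=M$, there exists $q$ with $h_c(q)=h_o$.

Let $\sigma$ be supported in $[1,n]$ and let $h\in D$ be real. Decompose $R_\sigma(h)$ according to the last contact $a\le0$ and the first contact $b\ge n+1$ of the stationary process. The term with $a=0$ and $b=n+1$ equals $\rho(h)\ee^{-F(h)(n+1)}Z_{n+1,h}(\sigma)$. By \eqref{eq:xi}, the general term is at most $\xi^2\ee^{-F(h)(b-a-n-1)}$ times this one. Therefore, if $\sigma^n$ is the restriction of $\omega$ to $[1,n]$,
\begin{equation}\label{eq:limitR}
\lim_{n\uparrow\infty}\frac1n\Exd_q[\log R_{\sigma^n}(h)]=f_q(h)-F(h)\,.
\end{equation}

Suppose that no $R_\sigma$ vanishes on some disc centered at $h_o$. We have $|R_{\sigma^n}|\le C^n$ on $D$ by \eqref{eq:R}, and $R_{\sigma^n}(h_o)\ge\ee^{-Mn}$. By (BC), the functions $\frac1n\Exd_q[\log R_{\sigma^n}]$ are holomorphic and uniformly bounded on a smaller disc. By Montel's theorem and \eqref{eq:limitR}, $f_q$ is analytic at $h_o$. This is impossible, since $f_q$ vanishes to the left of $h_o$ and is positive to its right.
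\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nozeros}]
We transfer the analyticity to the Taylor coefficients of $f_q$ at $q=0$, compute these coefficients, and show that a smallest pattern with a zero would make one of them singular.

\smallskip
\noindent\textit{Complex values of $q$.} The function $q\mapsto\Exd_q[G_n(h,\cdot)]$ is a polynomial of degree at most $n$. For $q\in[0,q_o]$ the charges stochastically dominate those with parameter $q_o$. Lemma \ref{lem:decay}, applied with parameter $q_o$ and $h_1=\min J$, thus bounds this polynomial by $C\ee^{-\gamma n}$ for all $q\in[0,q_o]$ and $h\in J$. By (B), it is bounded by $C\ee^{-\gamma n/2}$ on a bounded domain $U\supset[0,q_o]$.

By \eqref{eq:telescope}, the polynomials $q\mapsto\frac1n\Exd_q[\log Z_{n,h}]$ converge uniformly on $J\times U$ to an extension of $f_q(h)$ that is holomorphic in $q$. Write $f_q(h)=\sum_k\phi_k(h)q^k$ near $q=0$. By Lemma \ref{lem:separate}, all the functions $\phi_k$ extend holomorphically to one disc centered at $h_o$. After shrinking, we may suppose that this disc is $D$ and that $D\cap\mathbb R\subseteq J$.

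\smallskip
\noindent\textit{The coefficients $\phi_k$.} We claim that for $k\ge1$ and real $h\in D$
\begin{equation}\label{eq:phik}
\phi_k(h)=\sum_{|\sigma|=k}\nu(\sigma)\Phi_\sigma(h)\,,\qquad\Phi_\sigma:=\sum_{\tau\preceq\sigma}(-1)^{|\sigma|-|\tau|}\log R_\tau\,,
\end{equation}
where the first sum runs over patterns modulo translations. Constants may depend on $k$ from now on.

Cut a pattern $\sigma$ with $|\sigma|=k\ge2$ at a largest gap of its support. This gap has length $g\ge\diam\sigma/k$. Every $\tau\preceq\sigma$ splits into a left part $\tau'$ and a right part $\tau''$, each with fewer than $k$ non-zero entries. The alternating sums of $\log R_{\tau'}$ and of $\log R_{\tau''}$ vanish, so
\begin{equation}\label{eq:split}
\Phi_\sigma=\sum_{\tau\preceq\sigma}(-1)^{|\sigma|-|\tau|}\log\frac{R_\tau}{R_{\tau'}R_{\tau''}}\,.
\end{equation}
By \eqref{eq:R} and Lemma \ref{lem:pure},
\begin{equation}\label{eq:factor}
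|R_\tau-R_{\tau'}R_{\tau''}|\le C\ee^{-\gamma g}\qquad\text{on }D\,.
\end{equation}

Fix a real $h\in D$. For patterns supported in $[1,n]$ put $R^n_\sigma:=Z_{n,h}(\sigma)/Z_{n,h}(0)\in[\ee^{-M|\sigma|},1]$, and define $\Phi^n_\sigma$ accordingly. The ratio $R^n_\sigma$ is given by \eqref{eq:R} with the factor $\rho$ replaced, in each term, by $v_h(a_1)v_h(n-a_l)/v_h(n)$. Hence $R^n_\sigma-R_\sigma\to0$ when a fixed pattern is moved away from both ends of $[1,n]$. Bound \eqref{eq:factor} also holds for $R^n$. Indeed, a term whose points adjacent to the cut are $a'<a''$ factorizes up to the factor
\[
\frac{v_h(a''-a')\,v_h(n)}{v_h(n-a')\,v_h(a'')}=1+O(\ee^{-\gamma g})\,.
\]
So \eqref{eq:split} gives $|\Phi^n_\sigma|\le C\ee^{-\gamma\diam\sigma/k}$, uniformly in $n$. By M\"obius inversion $\log R^n_\sigma=\sum_{\tau\preceq\sigma}\Phi^n_\tau$, and therefore
\[
\Exd_q[\log Z_{n,h}]=\log Z_{n,h}(0)+\sum_{\sigma}q^{|\sigma|}\nu(\sigma)\Phi^n_\sigma\,,
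\]
where the sum runs over the patterns supported in $[1,n]$. Extract the coefficient of $q^k$, divide by $n$ and let $n\uparrow\infty$. Dominated convergence gives \eqref{eq:phik}.

\smallskip
\noindent\textit{Absence of zeros.} We prove by induction on $k$ that $R_\sigma$ has no zero in $D$ if $|\sigma|=k$. For $k=0$ we have $R_\sigma=1$. Assume the statement for all sizes smaller than $k$, and fix a concentric disc $D'$ with closure in $D$.

The functions $R_\tau$ with $|\tau|<k$ are bounded away from 0 on $D'$, uniformly in $\tau$. This follows by induction on $|\tau|$: for patterns of large diameter we use \eqref{eq:factor}, and the remaining patterns are finitely many up to translation.

By \eqref{eq:split} and \eqref{eq:factor}, there is thus $d$ such that every $\Phi_\sigma$ with $|\sigma|=k$ and $\diam\sigma>d$ extends holomorphically to $D'$, with the summable bound $C\ee^{-\gamma\diam\sigma/k}$. The function $\phi_k$ and the functions $\log R_\tau$ with $|\tau|<k$ are holomorphic on $D'$ too. Differentiating \eqref{eq:phik}, we conclude that the finite sum
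\[
\sum_{|\sigma|=k,\ \diam\sigma\le d}\nu(\sigma)\,\frac{\partial_zR_\sigma(z)}{R_\sigma(z)}
\]
agrees on the real diameter with a function holomorphic on $D'$, and so it has no pole in $D'$. At a zero of any of these $R_\sigma$ its residue would be strictly positive, because the weights $\nu(\sigma)$ are positive. Hence none of them vanishes in $D'$. Since $d$ can be taken arbitrarily large and $D'$ is arbitrary, the induction is complete.
\end{proof}

\end{document}
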